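\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{introsep}{Theorem~\ref{sep}}
\newtheorem*{introprod}{Theorem~\ref{prod}}
\newtheorem*{introcol}{Theorem~\ref{col}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}

\newcommand{\C}{\mathcal{C}}
\newcommand{\MCG}{\mathcal{MCG}}

\title{Invariant colourings and separability in measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve a measurable form of the separability problem for quasiconvex subgroups of hyperbolic groups, and of Reid's question on convex cocompact subgroups of mapping class groups. For any such $K<G$ and any finite $F\subset G-K$, some probability measure preserving action of $G$ has a $K$-invariant set of positive measure that is disjoint from its $F$-translates. On a finite probability space this would be separability itself, which fails in some hyperbolic groups.

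We also prove a measurable Ribes--Zalesskii theorem for products of any number of these subgroups. No residual finiteness or separability is assumed.

Both results come from invariant random colourings of graphs of infinite valence, which we obtain by cutting the graphs into finitely many forests.
\end{abstract}

\maketitle

\section{Introduction}

A subgroup is \textit{separable} if it is an intersection of subgroups of finite index. Hall \cite{Hall} proved that finitely generated subgroups of free groups are separable. Scott \cite{Scott} did the same for surface groups, and explained the geometric meaning: separability turns an immersion into an embedding in a finite cover.

By Haglund--Wise \cite{HW} and Agol \cite{Agol}, quasiconvex subgroups of cubulated hyperbolic groups are separable. Reid \cite[Question 3.5]{Reid} asked whether the same is true of convex cocompact subgroups of mapping class groups, and Hagen--Sisto \cite{HS} have verified this for some examples.

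The general results have been conditional. If all hyperbolic groups were residually finite, then all their quasiconvex subgroups would be separable by Agol--Groves--Manning \cite{AGM}, and Reid's question would have a positive answer by Behrstock--Hagen--Martin--Sisto \cite{BHMS}. However, a recent preprint \cite{OpenAI} constructs a torsion-free hyperbolic group that is not residually finite.

Here we show that the conclusions hold unconditionally once finite $G$-sets are replaced by probability spaces. Gaboriau--Lyons \cite{GL} made a replacement in the same spirit for von Neumann's problem.

\subsection{Separability in measure}

Throughout, $G$ is either a hyperbolic group, or the mapping class group $\MCG(S)$ of an orientable surface of genus $g$ with $p$ punctures, where $3g+p-3\geq 2$. Following Durham--Taylor \cite{DT}, we call a subgroup \textit{stable} if it is quasiconvex in the first case, and convex cocompact \cite{FM} in the second. We abbreviate `probability measure preserving' to p.m.p.

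\begin{defn}
A subgroup $K<G$ is \textit{separable in measure} if for every finite $F\subset G-K$ there is a p.m.p.\ action of $G$ on a space $\Omega$, and a $K$-invariant set $U\subset\Omega$ of positive measure, such that $fU\cap U=\emptyset$ for all $f\in F$.
\end{defn}

With $\Omega$ finite this is exactly separability. In one direction take the stabilizer of $U$. In the other take $\Omega=G/H$, where $H$ has finite index, contains $K$ and misses $F$. The disjointness corresponds to Scott's embedding, and it is the whole difficulty. The weaker condition $fU\neq U$ is met for every subgroup by the shift on $\{0,1\}^{G/K}$.

\begin{introsep}
Quasiconvex subgroups of hyperbolic groups, and convex cocompact subgroups of mapping class groups, are separable in measure.
\end{introsep}

To our knowledge the problem has not been posed in this form before, and for infinite $K$ the conclusion was available only through separability itself. We stress that the theorem produces no finite quotients, so it does not decide Reid's original question.

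It does apply where finite quotients cannot. In a torsion-free hyperbolic group that is not residually finite, every separable subgroup contains the finite residual, which is infinite and normal. By finiteness of height \cite{GMRS}, no quasiconvex subgroup of infinite index is then separable.

In Section \ref{examples} we show that finite generation is not enough in Theorem \ref{sep}, in either setting.

\subsection{Products of subgroups}

Ribes--Zalesskii \cite{RZ} proved that in a free group, a product of finitely generated subgroups is closed in the profinite topology. Minasyan \cite{Min} extended this to quasiconvex subgroups of a hyperbolic group. Mineh--Spriano \cite{MS} extended it to stable subgroups of a Morse local-to-global group, a class which includes mapping class groups. Both extensions assume that all such subgroups of the ambient group are separable. The measurable form needs no assumption.

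\begin{introprod}
Let $K_1,\dots,K_n$ be stable subgroups of $G$, let $g_0,\dots,g_n\in G$, and suppose that $W=g_0K_1g_1\cdots K_ng_n$ does not contain $1$. Then there is a p.m.p.\ action of $G$ with a finite measurable partition, each part $U$ of which satisfies $wU\cap U=\emptyset$ for all $w\in W$.
\end{introprod}

Thus $W$ is a set of measurable recurrence only if it contains $1$. On a finite space, the conclusion would say that $1$ is not in the profinite closure of $W$.

Our proof does not reach reducible subgroups of $\MCG(S)$. We leave the following open.

\begin{question}
Does Theorem \ref{prod} hold when the $K_i$ are stabilizers of curves?
\end{question}

\subsection{Invariant colourings}

The terms in the next statement are defined in Section \ref{background}. In a hyperbolic group, an $(L,m)$-family is a family of $L$-quasiconvex sets that covers no point more than $m$ times.

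\begin{introcol}
Given $L,m,R$ there exists $q$ such that every $(L,m)$-family has a canonical random $q$-colouring whose colour classes are $R$-separated.
\end{introcol}

The closest earlier result is Agol's \cite[Theorem 5.2]{Agol}, which gives invariant random colourings of graphs of bounded valence. To apply it to walls he first passes to a quotient in which the walls are compact, using Dehn filling and Wise's malnormal special quotient theorem. We colour the graph of infinite valence directly.

As in \cite{AGM}, the argument is an induction on height. We first colour the coarse intersections of members of the family, and transfer these colours to the edges of the graph that records which members are close. Hyperbolicity forbids monochromatic cycles, and a forest has a canonical random $2$-colouring. The family need not have any symmetry. This matters for Theorem \ref{prod}, where we colour families that are themselves random.

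\section{Background}\label{background}

We fix a left-invariant word metric $d$ on $G$. We write $N_r(P)$ for the closed $r$-neighbourhood of $P\subset G$, and $b(r)$ for the cardinality of a ball of radius $r$.

Let $\C$ be the Cayley graph if $G$ is hyperbolic, and the curve graph of $S$ if $G=\MCG(S)$. Fix a vertex $o$, put $\pi x=xo$ for $x\in G$, and write
\[
|x-y|=d_\C(\pi x,\pi y),\qquad (y\cdot y')_x=\tfrac12\big(|x-y|+|x-y'|-|y-y'|\big).
\]
The graph $\C$ is hyperbolic; for the curve graph this is due to Masur--Minsky \cite{MM1}. Choose $\delta$ so that geodesic triangles are $\delta$-thin. In particular, points of $[\pi x,\pi y]$ and $[\pi x,\pi y']$ at the same distance $t\leq(y\cdot y')_x$ from $\pi x$ are within $\delta$ of each other. Each side of a geodesic $n$-gon lies within $(n-2)\delta$ of the other sides when $n\geq3$, and within $\delta$ when $n=2$.

A path is a $\lambda$-\textit{quasigeodesic} if each subpath, with endpoints $u,v$ say, has length at most $\lambda d_\C(u,v)+\lambda$. We use the following standard facts.

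\begin{enumerate}
\item[(H1)] A $\lambda$-quasigeodesic is within Hausdorff distance $H(\lambda)$ of any geodesic with the same endpoints \cite[III.H.1.7]{BH}.
\item[(H2)] Given $C$ there exist $\ell,\lambda\geq1$ as follows. If each subpath of $\gamma$ of length at most $\ell$ has length at most $2C$ more than the distance between its endpoints, then $\gamma$ is a $\lambda$-quasigeodesic \cite[Chapter 3, Theorem 1.4]{CDP}.
\item[(H3)] If the endpoints of a geodesic are within $s$ of an $L$-quasiconvex set $A$, then the geodesic lies within $s+L+2\delta$ of $A$. Those of its points that are more than $s+2\delta$ from both endpoints lie within $L+2\delta$ of $A$. This follows from slimness of quadrilaterals.
\end{enumerate}

When $G=\MCG(S)$, fix a complete clean marking $\mu$ having $o$ as a base curve. For a connected proper essential subsurface $Y$, possibly an annulus but not a pair of pants, let $d_Y(x,y)$ be the diameter of the union of the subsurface projections of $x\mu$ and $y\mu$ to $Y$. Let $c_Y\in\C$ be a boundary curve of $Y$. Put $\rho(x,y)=\sup_Yd_Y(x,y)$. When $G$ is hyperbolic there are no $Y$, and we put $\rho=0$.

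The functions $d_Y$ and $\rho$ satisfy the triangle inequality, and $\rho$ is left-invariant. There are a constant $M\geq1$ and an increasing function $\Phi$ such that the following hold.

\begin{enumerate}
\item[(P1)] $|x-y|\leq Md(x,y)$ and $\rho(x,y)\leq Md(x,y)+M$.
\item[(P2)] If some geodesic $[\pi x,\pi y]$ is more than $M$ from $c_Y$, then $d_Y(x,y)\leq M$.
\item[(P3)] If $|x-y|\leq L$ and $\rho(x,y)\leq L$, then $d(x,y)\leq\Phi(L)$.
\end{enumerate}

For hyperbolic groups these are trivial. For mapping class groups they are the Lipschitz property of projections, the bounded geodesic image theorem, and a consequence of the distance formula \cite[Lemma 2.5, Theorems 3.1 and 6.12]{MM2}.

\begin{defn}
A non-empty set $P\subset G$ is $L$-\textit{stable} if $\pi P$ is $L$-quasiconvex in $\C$ and $\rho(x,y)\leq L$ for all $x,y\in P$.

An $(L,m)$-\textit{family} is a countable indexed family $(P_i)_{i\in I}$ of $L$-stable sets such that each point of $G$ lies in $P_i$ for at most $m$ indices $i$. A family is $R$-\textit{separated} if $d(P_i,P_j)>R$ whenever $i\neq j$.
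\end{defn}

A stable subgroup is $L$-stable for some $L$. In a hyperbolic group this is the definition. A convex cocompact subgroup quasi-isometrically embeds in the curve graph \cite{KL,Ham} and has uniformly bounded projections to proper subsurfaces, see \cite[Section 7]{KL} or \cite{DT}. So the left cosets of a stable subgroup form an $(L,1)$-family.

If $P$ is $L$-stable then (P1) gives
\begin{equation}\label{near}
\rho(x,y)\leq L_r:=L+2M(r+1)\qquad\text{for all }x,y\in N_r(P).
\end{equation}
Together with (H3), this shows that the $r$-neighbourhoods of the members of an $(L,m)$-family form an $(L_r+2\delta,\,mb(r))$-family.

A $q$-\textit{colouring} of a family is a map $I\to\{1,\dots,q\}$. A \textit{canonical random $q$-colouring} is a rule that assigns to each family under consideration a probability measure on its $q$-colourings, subject to the following condition. If $g\in G$ and $\phi\colon I\to I'$ is a bijection with $P'_{\phi(i)}=gP_i$, then $\phi$ carries the measure for $(P_i)$ to the measure for $(P'_{i'})$. We use the same term for graphs, and for families with marked subsets, where the isomorphisms must respect that structure. If $G$ permutes a family then its canonical random colouring is $G$-invariant.

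All our rules have finitely many rounds. In each round we have a countable set of objects determined by the earlier rounds, such as indices or components of a graph, and we make an independent uniform choice for each object. To see that a round is measurable, enumerate the objects using a fixed enumeration of the original indices. The resulting law does not depend on the enumeration, so a succession of such rounds is canonical.

\section{Coarse intersections}

This section contains the geometry. We show that a sequence of stable sets whose successive overlaps are far apart follows a quasigeodesic.

For a non-empty collection $\sigma$ of subsets of $G$, or of indices of a family, we write
\[
Z_r(\sigma)=\bigcap_{P\in\sigma}N_r(P).
\]
It is important in the next lemma that $E$ does not depend on $r$.

\begin{lem}\label{corner}
Given $L$ there exists $E=E(L)$, and given also $r$ there exists $C=C(L,r)$, as follows. Let $\sigma$ be a non-empty collection of $L$-stable sets and let $p\in Z_r(\sigma)$. Suppose that $(y\cdot y')_p>C$, and that each $P\in\sigma$ is within $r$ of at least one of $y,y'$. Then there exists $w\in Z_E(\sigma)$ with $|w-y|<|p-y|$ and $|w-y'|<|p-y'|$.
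\end{lem}

\begin{proof}
Set
\[
D=L+3\delta,\quad t=Mr+D+3\delta+1,\quad t'=t+2M+4D+1,\quad C=t'+Mr+2\delta.
\]
Both $[\pi p,\pi y]$ and $[\pi p,\pi y']$ have length more than $C$. Let $z,z'$ be the points of the first at distances $t,t'$ from $\pi p$. They are within $\delta$ of the corresponding points of the second. For each $P\in\sigma$, one of the two geodesics has both endpoints within $Mr$ of $\pi P$. So by (H3) there are $w_P,w'_P\in P$ with $\pi w_P$ within $D$ of $z$ and $\pi w'_P$ within $D$ of $z'$.

Let $P,Q\in\sigma$. The geodesic $[\pi w_P,\pi w_Q]$ lies within $2D$ of $z$, and $[\pi w'_P,\pi w'_Q]$ lies within $2D$ of $z'$. These two geodesics are more than $2M$ apart, so any $c_Y$ is more than $M$ from one of them. By (P2), either $d_Y(w_P,w_Q)\leq M$ or $d_Y(w'_P,w'_Q)\leq M$. In both cases $d_Y(w_P,w_Q)\leq 2L+M$. Also $|w_P-w_Q|\leq2D$, so (P3) gives
\[
d(w_P,w_Q)\leq E:=\Phi(2L+M+2D).
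\]
Hence $w=w_P$ lies in $Z_E(\sigma)$. Finally $|w-y|\leq|p-y|-t+D$ and $|w-y'|\leq|p-y'|-t+D+\delta$, and $t>D+\delta$.
\end{proof}

The following is a version for families of the finite height theorem of Gitik--Mitra--Rips--Sageev \cite{GMRS}.

\begin{cor}\label{height}
Let $\sigma$ be a set of more than $h=mb(E)$ indices of an $(L,m)$-family. Then the diameter of $Z_r(\sigma)$ is bounded in terms of $L$ and $r$.
\end{cor}

\begin{proof}
By the choice of $h$ we have $Z_E(\sigma)=\emptyset$. Let $p,y\in Z_r(\sigma)$. Lemma \ref{corner} with $y'=y$ shows that $|p-y|\leq C$. Now apply (\ref{near}) and (P3).
\end{proof}

\begin{lem}\label{path}
Given $L$ and $r\geq E(L)$ there exist $R_0=R_0(L,r)$, $\lambda$ and $B$ as follows. Let $\sigma_1,\dots,\sigma_k$ be non-empty collections of $L$-stable sets. Suppose that the sets $X_t=Z_r(\sigma_t\cup\sigma_{t+1})$ are non-empty for $1\leq t<k$, and that $d(X_{t-1},X_t)>R_0$ for $1<t<k$. Let $p_0\in Z_r(\sigma_1)$ and $p_k\in Z_r(\sigma_k)$. Then the following hold.
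\begin{enumerate}
\item There are $p_t\in X_t$ such that the concatenation $\gamma$ of geodesic segments $[\pi p_{t-1},\pi p_t]$, $1\leq t\leq k$, is a $\lambda$-quasigeodesic. Each segment other than the first and last has length at least $1$.
\item $\rho(p_0,p_k)\leq B$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $C=C(L,r)$, take $\ell,\lambda$ from (H2), and set $R_0=\Phi(\ell+L_r)$. Choose $p_t\in X_t$, for $1\leq t<k$, to minimize the integer $\sum_{t=1}^k|p_{t-1}-p_t|$. Both $p_{t-1}$ and $p_t$ lie in $Z_r(\sigma_t)$, so $\rho(p_{t-1},p_t)\leq L_r$. By (P3) it follows that $|p_{t-1}-p_t|>\ell$ for $1<t<k$.

Suppose that $(p_{t-1}\cdot p_{t+1})_{p_t}>C$ for some $t$. Lemma \ref{corner}, applied to $\sigma_t\cup\sigma_{t+1}$, gives a point $w$ whose projection is closer than $\pi p_t$ to both $\pi p_{t-1}$ and $\pi p_{t+1}$. Since $r\geq E$ we have $w\in X_t$, contradicting minimality.

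So all these Gromov products are at most $C$. A subpath of $\gamma$ of length at most $\ell$ contains at most one corner, and a Gromov product does not increase when its two arguments move along geodesics towards the base point. So (H2) applies and proves (1).

For (2), fix $Y$ and let $H=H(\lambda)$. Call a segment \textit{close} if it comes within $M+H$ of $c_Y$. Two points of $\gamma$ within $M+H$ of $c_Y$ bound a subpath of length at most $n_0=\lambda(2M+2H+1)$. So there are at most $n_0+2$ segments from the first close one to the last. Each contributes at most $L_r$ to $d_Y(p_0,p_k)$. The rest of $\gamma$ consists of at most two subpaths with no close segment, and each of these contributes at most $M$ by (H1) and (P2). We take $B=(n_0+2)L_r+2M$.
\end{proof}

\begin{cor}\label{cycle}
Let $r\geq E(L)$. There is no cyclic sequence $(\sigma_t)_{t\in\mathbb{Z}/n}$ of non-empty collections of $L$-stable sets such that the sets $X_t=Z_r(\sigma_t\cup\sigma_{t+1})$ are non-empty and $d(X_{t-1},X_t)>R_0(L,r)$ for all $t$.
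\end{cor}

\begin{proof}
Go round the cycle many times, starting and ending at $\sigma_1$, and apply Lemma \ref{path} with $p_0=p_k$. We obtain a closed $\lambda$-quasigeodesic of length at least $k-2$. This is impossible when $k>\lambda+2$.
\end{proof}

The last lemma of this section is a combination theorem of a familiar kind; compare Gitik \cite{Gitik} and Baker--Cooper \cite{BC}. Given two families, their \textit{incidence graph} is the bipartite graph joining a member of the first to a member of the second whenever they intersect. For a subgraph $T$ we write $|T|\subset G$ for the union of its vertices.

\begin{lem}\label{union}
Given $L$ there exist $R_1$ and $L'$ as follows. Let $T$ be a connected subgraph of the incidence graph of two $R_1$-separated families of $L$-stable sets.
\begin{enumerate}
\item The set $|T|$ is $L'$-stable.
\item Let $S_1,\dots,S_k$ be an embedded path in $T$, and let $x\in S_1$ and $y\in S_k$. Then each $\pi S_t$ comes within $L'$ of any geodesic $[\pi x,\pi y]$.
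\end{enumerate}
\end{lem}

\begin{proof}
Set $R_1=R_0(L,E)+2E$, and take a path and points as in (2). The sets $S_{t-1}$ and $S_{t+1}$ are distinct members of the same family, so their $E$-neighbourhoods are more than $R_0(L,E)$ apart. Thus Lemma \ref{path} applies with $\sigma_t=\{S_t\}$, $r=E$, $p_0=x$ and $p_k=y$.

It gives $\rho(x,y)\leq B$. By (H1) and (H3), the geodesic $[\pi x,\pi y]$ lies within $H(\lambda)+ME+L+2\delta$ of $\pi|T|$. Any two points of $|T|$ arise as $x$ and $y$, so this proves (1). For (2), the point $p_t$ is within $E$ of $S_t$, and $\pi p_t$ is within $H(\lambda)$ of $[\pi x,\pi y]$.
\end{proof}

\section{Constructing colourings}

We now turn these estimates into random colourings. The building blocks are two well-known facts. The first is the random greedy colouring; compare \cite[Theorem 5.2]{Agol}.

\begin{lem}\label{basic}
Let $\Gamma$ be a countable simple graph.
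\begin{enumerate}
\item If $\Gamma$ has valence at most $\Delta$, then it has a canonical random proper $(\Delta+1)$-colouring.
\item If the edges of $\Gamma$ are coloured with $n$ colours and no cycle is monochromatic, then $\Gamma$ has a random proper $2^n$-colouring that is canonical given the edge colouring.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), give the vertices independent uniform labels in $[0,1]$. The probability that some path with $k$ edges and decreasing labels starts at a given vertex is at most $\Delta^k/(k+1)!$. So almost surely each vertex starts only finitely many such paths. We may therefore recursively give each vertex the least colour not used by a neighbour of smaller label.

For (2), each edge colour defines a forest on the whole vertex set. Each tree of this forest has exactly two proper $2$-colourings. Choose one uniformly, independently over all trees of all $n$ forests. Give each vertex the list of its $n$ colours. The ends of an edge differ in the entry belonging to the colour of that edge.
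\end{proof}

\begin{thm}\label{col}
Given $L,m,R$ there exists $q$ such that every $(L,m)$-family has a canonical random $q$-colouring whose colour classes are $R$-separated.
\end{thm}

\begin{proof}
Let $(P_i)_{i\in I}$ be the family. Write $\Sigma_k(r)$ for the set of $\sigma\subset I$ with at least $k$ elements and $Z_r(\sigma)\neq\emptyset$. Each such $\sigma$ has at most $mb(r)$ elements, so $\Sigma_k(r)$ is countable. We prove the following by downward induction on $k$.

\smallskip
$(\ast_k)$ \textit{For all $r$ and $R$ there is a canonical random colouring of $\Sigma_k(r)$, with the number of colours bounded in terms of $L,m,r,R$, such that distinct $\sigma,\tau$ of the same colour satisfy $d(Z_r(\sigma),Z_r(\tau))>R$.}
\smallskip

The theorem is $(\ast_1)$ with $r=0$, restricted to singletons. Call distinct $\sigma,\tau$ \textit{adjacent} if $d(Z_r(\sigma),Z_r(\tau))\leq R$.

We start at $k=h+1$, with $h$ as in Corollary \ref{height}. Then $Z_r(\sigma)$ has bounded diameter. If $\tau$ is adjacent to $\sigma$, then every member of $\tau$ meets $N_{r+R}(Z_r(\sigma))$, and only boundedly many members of the family do so. Hence adjacency has bounded valence and Lemma \ref{basic}(1) applies.

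Now let $1\leq k\leq h$ and assume $(\ast_{k+1})$. Use it to colour $\Sigma_{k+1}(r)$ from a separate palette. It remains to properly colour the adjacency graph $\Gamma$ on those $\sigma\in\Sigma_k(r)$ with exactly $k$ elements.

Set $r'=\max(r+R,E)$. If $\{\sigma,\tau\}$ is an edge of $\Gamma$, then $\sigma\cup\tau$ has between $k+1$ and $2k$ elements. A point of $Z_r(\sigma)$ within $R$ of $Z_r(\tau)$ lies in $Z_{r'}(\sigma\cup\tau)$, so $\sigma\cup\tau\in\Sigma_{k+1}(r')$. Colour $\Sigma_{k+1}(r')$ using $(\ast_{k+1})$ with the parameters $r'$ and $R_0(L,r')$. Also order $I$ by independent uniform labels in $[0,1]$.

Give the edge $\{\sigma,\tau\}$ a colour that records two things:
\begin{itemize}
\item the colour of $\sigma\cup\tau$;
\item the unordered pair of subsets of $\{1,\dots,2k\}$ that gives the positions of $\sigma$ and $\tau$ in the ordered set $\sigma\cup\tau$.
\end{itemize}
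There are boundedly many edge colours. An edge is determined by its union and its positions. So two distinct edges of the same colour have distinct unions of the same colour, and the corresponding sets $Z_{r'}$ are more than $R_0(L,r')$ apart. By Corollary \ref{cycle} no cycle of $\Gamma$ is monochromatic. Lemma \ref{basic}(2) completes the induction.
\end{proof}

\subsection{Colouring marked families}

For products of subgroups we must keep apart sets that may be arbitrarily far from each other in $G$. The next proposition says that this is possible provided no member of the family is in conflict with itself.

\begin{prop}\label{marked}
Let $K_1,\dots,K_n$ be stable subgroups, where $n\geq0$. Given $L,m$ there exists $q$ as follows. Let $(P_i)_{i\in I}$ be an $(L,m)$-family with marked subsets $A_i,B_i\subset P_i$, possibly empty, such that
\[
A_iK_1\cdots K_n\cap B_i=\emptyset\qquad\text{for every }i.
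\]
Then there is a canonical random $q$-colouring such that $A_iK_1\cdots K_n\cap B_j=\emptyset$ whenever $i$ and $j$ have the same colour.
\end{prop}

\begin{proof}
We induct on $n$, for all lists of subgroups and all $L,m$ at once. For $n=0$, apply Theorem \ref{col} with $R=0$.

Let $n\geq1$. Increase $L$ so that each $K_l$ is $L$-stable. Take $R_1,L'$ from Lemma \ref{union} and set
\[
r=\Phi(L'+nL+n\delta),\qquad R=\max(R_1,r).
\]

\textit{Step 1: preliminary colours.} For $2\leq l\leq n$ put $A_i^l=N_r(P_i)\cap A_iK_1\cdots K_l$. Then $A_i^lK_l\cdots K_n\subset A_iK_1\cdots K_n$, so this set misses $B_i$. The product $K_l\cdots K_n$ has fewer than $n$ factors. So the inductive hypothesis applies to the family $(N_r(P_i))$ with marked subsets $A_i^l$ and $B_i$.

Take the common refinement of these colourings of $I$ and one from Theorem \ref{col}. We obtain a colouring $c$ whose classes are $R$-separated and which satisfies
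\begin{equation}\label{tails}
A_i^lK_l\cdots K_n\cap B_j=\emptyset\qquad\text{whenever }c(i)=c(j)\text{ and }2\leq l\leq n.
\end{equation}
Using Theorem \ref{col} again, colour the left cosets of $K_1$ so that the classes are $R$-separated.

\textit{Step 2: absorbing $K_1$.} Fix a colour $\alpha$ of $c$ and a coset colour $\beta$. Form a bipartite graph $\Gamma_{\alpha\beta}$ as follows. Its vertices are the $P_i$ of colour $\alpha$, and the cosets of colour $\beta$ that meet $A_i$ for some such $i$. Join $P_i$ to a coset when that coset meets $A_i$.

For a component $T$, let $A_T$ be the union of the cosets in $T$, and let $B_T$ be the union of the $B_j$ with $P_j$ in $T$. Each point of $G$ lies in at most two vertices of $\Gamma_{\alpha\beta}$. So by Lemma \ref{union}(1) the sets $|T|$ form an $(L',2)$-family. We claim that
\begin{equation}\label{self}
A_TK_2\cdots K_n\cap B_T=\emptyset.
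\end{equation}

Suppose not. Then there are points $x_1,\dots,x_n$ such that the coset $x_1K_1$ is in $T$, $x_l\in x_{l-1}K_l$ for $2\leq l\leq n$, and $x_n\in B_j$ for some $P_j$ in $T$. Take an embedded path in $T$ from $x_1K_1$ to $P_j$, and let $P_i$ be its second vertex. By the definition of the edges, $x_1\in A_iK_1$. By Lemma \ref{union} there exists $u\in P_i$ with $\pi u$ within $L'$ of $[\pi x_1,\pi x_n]$, and $\rho(u,x_1)\leq L'$.

If $n=1$, then (P3) gives $d(u,x_1)\leq r\leq R$. As $u\in P_i$ and $x_1\in P_j$, this forces $i=j$. So $x_1\in A_iK_1\cap B_i$, contrary to hypothesis.

If $n\geq2$, then $[\pi x_1,\pi x_n]$ lies within $n\delta$ of the union of the geodesics $[\pi x_{l-1},\pi x_l]$. Each of these lies within $L$ of $\pi(x_lK_l)$. So for some $l\geq2$ there is $y\in x_lK_l$ with $|u-y|\leq L'+n\delta+L$. Consecutive terms of $x_1,\dots,x_{l-1},y$ lie in a common $L$-stable coset, so $\rho(u,y)\leq L'+nL$. By (P3), $d(u,y)\leq r$. Since $y\in A_iK_1\cdots K_l$, we have $y\in A_i^l$. But $x_n\in yK_l\cdots K_n\cap B_j$, contradicting (\ref{tails}). This proves (\ref{self}).

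\textit{Step 3: final colours.} By (\ref{self}), the inductive hypothesis applies to the family $(|T|)$ with marked subsets $A_T,B_T$ and subgroups $K_2,\dots,K_n$. Use it to colour the components of each $\Gamma_{\alpha\beta}$, independently for each pair $(\alpha,\beta)$. Write $T_\beta(i)$ for the component of $\Gamma_{c(i)\beta}$ that contains $P_i$. The final colour of $i$ consists of $c(i)$ and the colours of $T_\beta(i)$ for all $\beta$. This is canonical, and the number of colours is bounded in terms of $L$, $m$ and the subgroups.

Suppose that $i$ and $j$ have the same final colour and that $aK_1\cdots K_n$ meets $B_j$, where $a\in A_i$. Let $\beta$ be the colour of $aK_1$. Then $aK_1\subset A_{T_\beta(i)}$, so $A_{T_\beta(i)}K_2\cdots K_n$ meets $B_{T_\beta(j)}$. This is impossible, because $T_\beta(i)$ and $T_\beta(j)$ are components of the same graph and have the same colour.
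\end{proof}

\section{Proofs and examples}

\subsection{Subgroups}

\begin{thm}\label{sep}
Quasiconvex subgroups of hyperbolic groups, and convex cocompact subgroups of mapping class groups, are separable in measure.
\end{thm}

\begin{proof}
Let $K$ be stable and let $F\subset G-K$ be finite. Choose $R\geq d(1,f)$ for all $f\in F$, and apply Theorem \ref{col} to the family $G/K$. Let $\Omega$ be the space of $q$-colourings of $G/K$ with $R$-separated classes, with the action $(gc)(xK)=c(g^{-1}xK)$. The random colouring is canonical, so its law is a $G$-invariant probability measure on $\Omega$.

For some colour $\alpha$, the set $U=\{c:c(K)=\alpha\}$ has measure at least $1/q$. It is $K$-invariant, and $fU=\{c:c(fK)=\alpha\}$. For $f\in F$ the cosets $K$ and $fK$ are distinct and within $R$ of each other, so $fU\cap U=\emptyset$.
\end{proof}

For fixed $G$, the lower bound $1/q$ depends only on $R$ and the stability constant of $K$.

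\subsection{Products}

\begin{thm}\label{prod}
Let $K_1,\dots,K_n$ be stable subgroups of $G$, let $g_0,\dots,g_n\in G$, and suppose that $W=g_0K_1g_1\cdots K_ng_n$ does not contain $1$. Then there is a p.m.p.\ action of $G$ with a finite measurable partition, each part $U$ of which satisfies $wU\cap U=\emptyset$ for all $w\in W$.
\end{thm}

\begin{proof}
Put $h_l=g_0\cdots g_{l-1}$, $K'_l=h_lK_lh_l^{-1}$ and $g=(g_0\cdots g_n)^{-1}$. The subgroups $K_l'$ are stable, and $W=K'_1\cdots K'_ng^{-1}$. So $g\notin K'_1\cdots K'_n$.

For $x\in G$ let $P_x=\{x,xg\}$, $A_x=\{x\}$ and $B_x=\{xg\}$. These form an $(L,2)$-family for some $L$, it is permuted by $G$, and $A_xK'_1\cdots K'_n\cap B_x=\emptyset$. Proposition \ref{marked} gives a $G$-invariant random $q$-colouring $c$ of $G$. If $w\in W$ then $B_{xw}\subset A_xK'_1\cdots K'_n$, so $c(x)\neq c(xw)$.

Let $\Omega$ be the space of $q$-colourings with this last property, and partition it by the value of $c(1)$. If $U=\{c:c(1)=\alpha\}$ then $wU=\{c:c(w)=\alpha\}$, which is disjoint from $U$.
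\end{proof}

\subsection{Examples}\label{examples}

We first show that stability cannot be weakened to finite generation. Suppose that $G/K$ has an infinite subset in which every ordered pair of distinct points is a translate of $(K,fK)$. If $U$ is $K$-invariant and $fU\cap U=\emptyset$, then $U$ has infinitely many pairwise disjoint translates, and so has measure zero. Thus $K$ is not separable in measure.

Let $Q$ be Houghton's group $H_3$. It is finitely presented \cite{Brown}. It acts on a countably infinite set, contains all finitely supported permutations, and has point stabilizers isomorphic to itself.

The Rips construction \cite{Rips} gives a hyperbolic group $G$ that maps onto $Q$ with finitely generated kernel. The preimage $K$ of a point stabilizer is finitely generated, and $G$ acts $2$-transitively on the infinite set $G/K$. So $K$ is not separable in measure.

Next let $A$ be a finitely generated free group mapping onto $Q$, and let $K<A\times A$ be the fibre product. This is finitely generated \cite{Mih}. We may identify $(A\times A)/K$ with $Q$, on which the two factors act by left and right multiplication. The orbit of a pair $(a,a')$ is then determined by the conjugacy class of $a^{-1}a'$. Consider the transpositions that move a given point. The product of any two distinct ones is a $3$-cycle, and all $3$-cycles are conjugate in $Q$. So $K$ is not separable in measure in any group containing $A\times A$. This includes $\MCG(S)$ when $S$ has genus at least two.

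Finally, independent labels on $G/K$, which suffice in bounded valence, cannot prove Theorem \ref{sep}. Let $K$ be infinite and almost malnormal, and give $[0,1]^{G/K}$ the product measure $\nu$. Every $K$-orbit in $G/K$ other than $\{K\}$ is infinite, so $K$ acts ergodically on the remaining coordinates. Up to a null set, a $K$-invariant set $U$ therefore depends only on the coordinate $K$. For $f\notin K$ the sets $U$ and $fU$ are independent, so $\nu(fU\cap U)=\nu(U)^2$. The choices made for whole trees in Lemma \ref{basic}(2) are what avoid this obstruction.

\end{document}
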